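\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbf M}
\newcommand{\Ic}[1]{\mathbf I_{#1,\mathrm c}}
\newcommand{\Zc}[1]{\mathbf Z_{#1,\mathrm c}}
\newcommand{\Il}{\mathbf I_{n,\mathrm{loc}}(X)}
\newcommand{\Zl}{\mathbf Z_{n,\mathrm{loc}}(X)}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\on}{\mathbin{\llcorner}}
\newcommand{\si}{\sigma}
\newcommand{\lam}{\lambda}
\renewcommand{\d}{\partial}

\begin{document}
\title{Higher rank hyperbolicity beyond Euclidean volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
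Kleiner and Lang proved a Morse Lemma in spaces of asymptotic rank
$n\ge2$ for quasi-minimizing $n$-cycles whose mass in $r$-balls is
$O(r^n)$. Under the same assumptions on the space, we prove it for growth
$\exp(r^\alpha)$ with $\alpha<1/(n+1)$. The main step is an isoperimetric
inequality that needs no density or covering hypothesis: every $n$-cycle
of large mass $m$ bounds a chain of mass $m(\log m)^{O(1)}$. For proper
$\CAT(0)$ spaces of asymptotic rank two we obtain $O(m\log m)$, which is
optimal by an example of Stadler.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
In a Gromov hyperbolic space, loops have fillings of linear area, and a
path of length $m$ passes within $O(\log m)$ of every point of a geodesic
with the same endpoints. Neither statement restricts how often the curve
visits a given ball. Kleiner and Lang~\cite{KL} carried much of
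hyperbolic geometry over to $n$-cycles in spaces of asymptotic rank $n$.
Their Morse Lemma, however, requires \emph{controlled density}, that is, a
uniform bound $Cr^n$ on the mass in large $r$-balls. The refinement of
this result by Goldhirsch and Lang~\cite{GL} has the same hypothesis, as
does their linear isoperimetric inequality. For an arbitrary cycle of mass
$m$, the available filling estimate has been Wenger's bound
$o(m^{(n+1)/n})$~\cite{Wen}.

Gromov~\cite[6.B$_2$]{Gro} conjectured a linear bound for cocompact
$\CAT(0)$ spaces. In $\CAT(0)$ spaces of asymptotic rank two, the bound
$m^{1+\delta}$ was obtained for surfaces of fixed genus by Dru\c tu, Lang,
Papasoglu and Stadler~\cite{DLPS}. Lang, Stadler and Urech~\cite{LSU}
proved it for all cycles when the asymptotic Nagata dimension is finite.
Under this covering hypothesis Peteranderl~\cite{Pet} then proved the
linear bound in every rank. Without it the linear bound is false:
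Stadler~\cite{Sta} constructed, for each $n\ge2$, a proper $\CAT(0)$ space
of asymptotic rank $n$ whose filling function is at least $c\,m\log m$.
To our knowledge, no power saving over the Euclidean exponent was known
for general $\CAT(0)$ spaces of rank $n\ge2$.

In this paper we show that the loss over the linear bound is at most
polylogarithmic, and we determine its worst possible order for $\CAT(0)$
spaces of rank two. We then extend the Morse Lemma to cycles of stretched
exponential growth.

\subsection{Setup}
Throughout, $n\ge2$, and $X$ is a proper metric space with the two
properties assumed in~\cite{KL}.
\begin{enumerate}
\item[(CI$_n$)] For $0\le k\le n$, every integral $k$-cycle $R$ in an
$r$-ball has a filling of mass at most $c\,r\,\M(R)$.
\item[(AR$_n$)] The asymptotic rank of $X$ is at most $n$: no asymptotic
cone contains an $(n+1)$-dimensional normed ball.
\end{enumerate}
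The first holds whenever $X$ has a convex bicombing
\cite[Definition~7.1]{KL}, in particular for $\CAT(0)$ and Busemann spaces.

We use the groups $\Ic{k}(X)$ and $\mathbf I_{k,\mathrm{loc}}(X)$ of
compactly supported and locally integral currents, and their cycle
subgroups, as in~\cite[Section~2]{KL}. Balls $B_x(r)$ are closed. For
$Z\in\Zc n(X)$, let $\Fill(Z)$ be the least mass of a filling. For
$Z\in\Zl$, put
\[
\Fill_{x,r}(Z):=\inf\{\M(V):V\in\Ic{n+1}(X),\
\spt(Z-\d V)\cap B_x(r)=\emptyset\}.
\]
This is $r^{n+1}F_{x,r}(Z)$ in the notation of~\cite{KL}.

A current $S\in\Il$ is \emph{$(Q,a)$-quasi-minimizing mod} a closed set
$Y\supset\spt(\d S)$ if $\M(S\on B_x(r))\le Q\,\M(T)$ for all
$x\in\spt(S)$, almost all $r\in(a,d(x,Y))$, and all fillings $T$ of
$\d(S\on B_x(r))$. For $Y=\spt(\d S)$ we call $S$ a
\emph{$(Q,a)$-quasi-minimizer}.

\subsection{Almost linear fillings}

\begin{theorem}[filling]\label{thm:fill}
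There is a constant $C=C(X,n)$ such that the following holds for all
$m\ge16$ and all $Z\in\Zc n(X)$ with $\M(Z)\le m$.
\begin{enumerate}
\item $\Fill(Z)\le C(\log m)^n(\log\log m)^{n+2}\,\M(Z)$.
\item If $X$ has a convex bicombing, then
\[
\Fill(Z)\le C(\log m)^{n-1}(\log\log m)^{n+1}\,\M(Z).
\]
\item If $X$ is $\CAT(0)$ and $n=2$, then
$\Fill(Z)\le C(\log m)\,\M(Z)$.
\end{enumerate}
\end{theorem}

By~\cite[Theorem~1]{Sta}, part~(3) is optimal up to the constant. Part~(2)
shows that Gromov's conjecture holds up to a polylogarithmic factor, even
without cocompactness.

The proof of~(1) and~(2) absorbs a simplicial approximation of a
minimizing filling, an idea due to Peteranderl~\cite{Pet}. It also
compares approximations at successive scales, as in~\cite{BWY,LSU}. In
place of covers of bounded multiplicity we cut along spheres with
exponentially distributed radii. Such decompositions go back to Linial and
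Saks~\cite{LS} and Bartal~\cite{Bar}, and Lee and Naor~\cite{LN} used
random partitions in a similar way for Lipschitz extension. The resulting
logarithmic losses are initially too large to absorb, because Wenger's
theorem gives no rate. We obtain a first rate by examining a ball in which
the filling has nearly least density. Part~(3) has a separate proof, based
on a version of Dehn's algorithm for loops in distance spheres.

\subsection{Divergence, Morse Lemma, and visibility}
Put $\alpha_X:=1/n$ if $X$ has a convex bicombing, and $\alpha_X:=1/(n+1)$
otherwise. In this subsection we fix $0<\alpha<\alpha_X$, $Q\ge1$ and
$a\ge0$. The constants $r_0$ and $b$ depend only on $X,n,\alpha,Q,a$.

The first result improves the lower bound $cr^{n+1}$
of~\cite[Lemma~3.4]{KL}. It has no growth hypothesis.

\begin{theorem}[divergence]\label{thm:div}
If $Z\in\Zl$ is $(Q,a)$-quasi-minimizing mod $Y$, $x\in\spt(Z)$, and
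$r_0\le r<d(x,Y)$, then $\Fill_{x,r}(Z)\ge\exp(r^\alpha)$.
\end{theorem}

We call $S,S'\in\Il$ \emph{weakly asymptotic} if $\d S=\d S'$ and there is
an $\alpha'<\alpha_X$ such that $\Fill_{p,r}(S-S')\le\exp(r^{\alpha'})$
for all large $r$. This does not depend on $p$. It is implied by the
condition $F_\infty(S-S')<\infty$ of~\cite{KL}, which means that
$\Fill_{p,r}(S-S')=O(r^{n+1})$. For $E\ge e$, we say that $S$ has
\emph{$(E,\alpha)$-growth at $x$} if
\[
\|S\|(B_x(r))\le E\exp(r^\alpha)\quad\text{for all }r>0.
\]

\begin{theorem}[Morse Lemma]\label{thm:morse}
Let $Z\in\Zl$ be weakly asymptotic to $0$ and $(Q,a)$-quasi-minimizing mod
$Y$. If $Z$ has $(E,\alpha)$-growth at $x\in\spt(Z)$, then
\[
d(x,Y)\le b\,(\log E)^{1/\alpha}.
\]
In particular, this holds with $E=e+\M(Z)$ whenever $Z$ has compact
support.
\end{theorem}

\begin{theorem}[asymptotic Morse Lemma]\label{thm:amorse}
Let $S\in\Il$ be a $(Q,a)$-quasi-minimizer with $(E,\alpha)$-growth at
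every point. Then $S$ is weakly asymptotic to an area-minimizing
$\tilde S\in\Il$. For every such $\tilde S$, the Hausdorff distance
between $\spt(S)$ and $\spt(\tilde S)$ is at most $b\,(\log E)^{1/\alpha}$.
\end{theorem}

For $n\ge2$ these results contain Theorems~1.2, 5.1 and~5.7 of~\cite{KL};
see the comment after the proof of Theorem~\ref{thm:amorse}. For cycles
with controlled density they show that the Morse constant grows only
polylogarithmically with the density bound. We can also replace the error
$\epsilon\,d(p,x)$ in the visibility property~\cite[Theorem~1.5]{KL} by a
polylogarithmic one.

\begin{corollary}[visibility]\label{cor:vis}
Suppose that $X$ has a convex bicombing and asymptotic rank $n$. Let
$S\in\Zl$ be a $(Q,a)$-quasi-minimizer with $\|S\|(B_p(r))\le C_0r^n$ for
some $p$ and all $r>a$. Then every $x\in\spt(S)$ is within distance
$b'(\log(e+d(p,x)))^{1/\alpha}$ of a ray from $p$ to the limit set of $S$,
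where $b'=b'(X,\alpha,Q,a,C_0)$.
\end{corollary}

Two gaps remain. For $n\ge3$, and for general spaces with $n=2$, we do not
know whether the factor $\log m$ suffices in Theorem~\ref{thm:fill}. Nor
do we know whether $\alpha$ can be taken up to $1$ in
Theorem~\ref{thm:morse}. It cannot exceed $1$: in
$\mathbb H^2\times\R^{n-1}$, the boundary of the product of a half-disk of
radius $r$ with $[-r,r]^{n-1}$ has mass $e^{O(r)}$ and contains a flat
$n$-ball of radius $r$.

\section{Preliminaries}

The letter $C$ denotes constants that depend only on $X$ and $n$ and may
change from line to line. Further dependence is shown by a subscript.

\subsection{Known results}
The \emph{slice} of $S$ by the sphere of radius $t$ about $x$ is
$\d(S\on B_x(t))-(\d S)\on B_x(t)$. It is supported in that sphere and in
$\spt(S)$, it is integral for almost every $t$, and the integral over $t$
of the mass measures of the slices is at most $\|S\|$ (coarea inequality).
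We use the following facts from~\cite{KL}.
\begin{enumerate}
\item[(F1)] For $0\le k\le n$, every $R\in\Zc k(X)$ has a mass-minimizing
filling $S$, supported within distance $C\,\M(S)^{1/(k+1)}$ of $\spt(R)$.
If $k\ge1$, then $\M(S)\le C\,\M(R)^{(k+1)/k}$ (Theorems~2.2 and~2.4).
\item[(F2)] Given $C_0,\epsilon>0$, if $r$ is large enough, then every
$Z\in\Zc n(X)$ with $\M(Z)\le C_0r^n$ and with support in an $r$-ball
satisfies $\Fill(Z)<\epsilon r^{n+1}$ (Theorem~4.4, due to
Wenger~\cite{Wen}).
\item[(F3)] A sequence of locally integral currents with locally bounded
masses and boundary masses has a weakly convergent subsequence. In
dimension $n$ the convergence can be taken in the local flat topology, and
limits of minimizers are minimizing (Theorem~2.3). Cycles $Z_i$ converge
to $0$ in that topology if and only if $\Fill_{x,r}(Z_i)\to0$ for all
$x,r$ (Lemma~5.5).
\item[(F4)] If $Z\in\Zl$ is $(Q,a)$-quasi-minimizing mod $Y$,
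$x\in\spt(Z)$, and $4a<r<d(x,Y)$, then $\Fill_{x,r}(Z)\ge cr^{n+1}$, where
$c=c(X,n,Q)>0$ (Lemma~3.4).
\end{enumerate}
Theorem~\ref{thm:fill} is a bound for the non-decreasing function
\[
H(m):=\sup\bigl(\{1\}\cup\{\Fill(Z)/\M(Z):
Z\in\Zc n(X),\ 0<\M(Z)\le m\}\bigr),
\]
which is finite by (F1).

\subsection{Loops}\label{ss:loops}
By~\cite{BDP}, an integral $1$-cycle $\gamma$ is a countable sum of closed
Lipschitz curves in $\spt(\gamma)$ of total length $\M(\gamma)$. Suppose
that $X$ is geodesic and $\spt(\gamma)\subset B_x(r)$. Divide each curve
longer than $2r$ into arcs of length between $r$ and $2r$, and join the
division points to $x$. This writes $\gamma$ as a sum of closed curves in
$B_x(r)$, each of length at most $4r$, with total length at most
$3\,\M(\gamma)$. Those of length less than $r$ lie in $\spt(\gamma)$.

\subsection{Minimal simplices}
Let $\mathcal S_*$ be the oriented simplicial chain complex whose
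$k$-simplices are the products $x_0\wedge\dots\wedge x_k$ of points of
$X$. Define a chain map $\iota\colon\mathcal S_k\to\Ic k(X)$ for
$k\le n+1$ by sending each vertex to itself and, inductively, each simplex
$\Delta$ to a minimizing filling of $\iota\d\Delta$. By (CI$_0$) and (F1),
if the vertices of a $k$-simplex $\Delta$ have diameter at most $r$, then
$\iota\Delta$ has mass at most $Cr^k$ and lies within distance $Cr$ of
them.

Let $\epsilon(r)$ be the supremum of $\M(\iota\Delta)/r^{n+1}$ over all
$(n+1)$-simplices of diameter at most $4r$. By (F2) and the definition of
$H$,
\begin{equation}\label{eq:eps}
\epsilon(r)\le C,\qquad \lim_{r\to\infty}\epsilon(r)=0,\qquad
r\,\epsilon(r)\le C\,H(Cr^n).
\end{equation}

\subsection{Extremal fillings}
The next lemma gives a lower density bound that also holds at boundary
points. Similar variational arguments appear in
\cite[Proposition~4.2]{HKS} and~\cite[Proposition~3.1]{GL}.

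\begin{lemma}[extremal filling]\label{lem:ext}
Suppose that $Z\in\Zc n(X)$ satisfies $\Fill(Z)>K\,\M(Z)$, where $K\ge1$.
Then there is a $V\in\Ic{n+1}(X)$ with the following properties, where
$\mu_x(t):=\|V\|(B_x(t))$.
\begin{enumerate}
\item $K\,\M(\d V)<\M(V)\le\Fill(Z)$, and $\Fill(\d V')=\M(V')$ whenever
$V'=V\on B$ is an integral current.
\item $\M(\d(V\on B_x(t)))\le\mu_x(t)/K+2\mu_x'(t)$ for all $x$ and almost
all $t>0$.
\item $\mu_x(t)\ge\delta t^{n+1}$ for $x\in\spt(V)$ and $0<t\le K$, where
$\delta=\delta(X,n)>0$.
\end{enumerate}
In particular, for $r\le1$, $\spt(V)$ is covered by at most
$C\,\M(V)r^{-n-1}$ balls of radius $r$ centered on it.
\end{lemma}

\begin{proof}
Let $V_0$ be a minimizing filling of $Z$. Let $\mathcal A$ be the set of
integral currents $V$ with $\M(V)+\M(V_0-V)\le\M(V_0)$, or equivalently
$\|V\|+\|V_0-V\|=\|V_0\|$. Its elements are minimizing and supported in
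$\spt(V_0)$, and their integral restrictions belong to $\mathcal A$.

Both $\M(V)$ and $\M(V_0-V)$ are weakly lower semicontinuous. Hence
$\mathcal A$ is weakly closed and $\M$ is continuous on it. By (F3), the
function $K\,\M(\d V)-\M(V)$ attains its minimum on $\mathcal A$ at some
$V$. The value at $V_0$ is negative, so (1) holds.

Comparison of $V$ with $V-V\on B_x(t)$ gives
\[
K\|\d V\|(B_x(t))\le\mu_x(t)+K\mu_x'(t)
\]
for almost every $t$. Adding the mass of the slice yields~(2).

By (1), (2) and (F1), $\mu_x\le C(\mu_x/K+2\mu_x')^{(n+1)/n}$. At almost
every $t$ with $\mu_x(t)>0$, it follows that either
$\mu_x(t)\ge K^{n+1}/C$ or $\mu_x(t)\le C\mu_x'(t)^{(n+1)/n}$. Integration
gives~(3). For the last assertion, take a maximal $r$-separated subset of
$\spt(V)$.
\end{proof}

\section{Cutting and deforming currents}

\subsection{Cutting along spheres}\label{ss:cut}
Below, $\si=(i_0,\dots,i_k)$ is a tuple of indices, $\dim\si:=k$, and
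juxtaposition denotes concatenation. Sums over $\si$ run over increasing
tuples.

\begin{lemma}[cutting]\label{lem:cut}
Let $A\subset X$ be a compact set covered by balls $B_{x_i}(r)$,
$i=1,\dots,N$, and let $\lam\ge\log(N+1)/r$. Let $\mathcal F$ be a finite
family of integral currents in $A$, with weights $w_S>0$. On the chain
complex generated by $\mathcal F$ there are additive maps
$S\mapsto S_\si$, alternating in $\si$, such that $S_\si$ is an integral
current of dimension $\dim S-\dim\si$ and
\begin{enumerate}
\item $\spt(S_\si)\subset\spt(S)\cap\bigcap_{i\in\si}B_{x_i}(2r)$;
\item the $S_i$ are the restrictions of $S$ to the sets of a fixed Borel
partition of $A$, and
\[
(\d S)_\si=\sum_iS_{i\si}+(-1)^{\dim\si}\d S_\si;
\]
\item $\displaystyle\sum_{S\in\mathcal F}w_S\sum_\si
(2\lam)^{-\dim\si}\M(S_\si)\le4\sum_{S\in\mathcal F}w_S\M(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\lam r=\log(N+1)$. For radii $\rho_i\in(r,2r)$, to be
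chosen below, let $I_i$ and $O_i$ denote restriction to $B_{x_i}(\rho_i)$
and to its complement. Let $D_i$ denote the corresponding slice. Then
\[
\d I_i=I_i\d+D_i,\qquad \d O_i=O_i\d-D_i,\qquad \d D_i=-D_i\d.
\]
For $\tau\subset\{1,\dots,j\}$, let $W_j^\tau$ be the composition of $j$
operators, applied in the order $i=1,\dots,j$, of which the $i$th is $D_i$
if $i\in\tau$ and $O_i$ otherwise. If $\tau$ is increasing or empty and
$j$ exceeds all its entries, put
\[
S_{\tau j}:=I_jW_{j-1}^\tau S.
\]
Extend this definition by alternation. Then (1) and the first part of~(2)
are clear.

The support of $W_j^\tau S$ misses $B_{x_i}(r)$ for all $i\le j$. Thus
$W_N^\tau S=0$, and so $W_j^\tau S=\sum_{i>j}S_{\tau i}$. Now move $\d$
through the word that defines $S_\si$, where $\si$ is increasing with last
entry $j$. The operator $I_j$ produces $W_j^\si S=\sum_{i>j}S_{\si i}$.
Each $O_i$ produces $S_{\si\cup\{i\}}$, with sign
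$(-1)^{\#\{l\in\si:\,l>i\}}$. Hence
\begin{equation}\label{eq:bdry}
\d S_\si=(-1)^{\dim\si}(\d S)_\si+\sum_iS_{\si i},
\end{equation}
which is equivalent to the formula in~(2).

To choose the radii, consider the probability density
\[
\phi(t):=\lam\,\frac{N+1}N\,e^{-\lam(t-r)}\quad\text{on }(r,2r)
\]
and its tail $\psi(t):=\int_t^\infty\phi$. Then $\phi\le\lam(\psi+1/N)$.
Let $\phi_j,\psi_j$ be the compositions of $\phi,\psi$ with $d(x_j,\cdot)$,
and put $z:=1/(2\lam)$. Define functions on $X$ by
\[
f_N:=0,\qquad f_{j-1}:=\psi_j+(1-\psi_j+z\phi_j)f_j.
\]
Since $1-\psi_j+z\phi_j\le1-\psi_j/2+1/(2N)$, downward induction gives
$f_j\le2(1+1/(2N))^{N-j}\le4$. The quantity
\[
\Psi_j:=\sum_{S\in\mathcal F}w_S\Bigl(
\sum_{\si\subset\{1,\dots,j\}}z^{\dim\si}\M(S_\si)
+\sum_{\tau\subset\{1,\dots,j\}}z^{\#\tau}\int f_j\,d\|W_j^\tau S\|\Bigr)
\]
depends only on $\rho_1,\dots,\rho_j$. For an integral current $R$, the
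coarea inequality shows that the $\phi$-average over $\rho_j$ of
\[
\M(I_jR)+\int f_j\,d\|O_jR\|+z\int f_j\,d\|D_jR\|
\]
is at most $\int f_{j-1}\,d\|R\|$. We can therefore choose the radii one
after another so that all currents involved are integral and
$\Psi_j\le\Psi_{j-1}$. The inequality $\Psi_N\le\Psi_0$ gives~(3).
\end{proof}

By normalizing the weights, we can obtain (3) for two weighted families at
once, with $8$ in place of $4$.

\subsection{Simplicial approximation}\label{ss:approx}
Let $\eta$ be one of the following two homomorphisms on $\Ic d(X)$, both
of which vanish on boundaries:
\begin{itemize}
\item $d=0$, and $\eta\colon\Ic0(X)\to\mathbb Z$ is the total multiplicity;
\item $d=2$, and $\eta=\d\colon\Ic2(X)\to\Zc1(X)$.
\end{itemize}
Given a cutting as in Lemma~\ref{lem:cut}, write
$x_\si:=x_{i_0}\wedge\dots\wedge x_{i_k}$ and
\[
\Pi S:=\sum_{\dim\si=\dim S-d}x_\si\otimes\eta(S_\si).
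\]
This is a simplicial chain with coefficients in the target of $\eta$, and
it is zero if $\dim S<d$. Since
$\d\Pi S=\sum_\tau x_\tau\otimes\eta(\sum_iS_{i\tau})$, assertion~(2) of
the lemma shows that $\Pi$ is a chain map. If $\dim S=d$, the coefficients
of $\Pi S$ add up to $\eta(S)$. For a simplicial chain $c$, let $|c|$ be
the sum of the absolute values, respectively the masses, of its
coefficients.

Now let $V\in\Ic{n+1}(X)$, $T:=\d V$, $s>0$, and $r_j:=2^{-j}s$. Suppose
that $1\le\ell_0\le\ell_1\le\cdots$ and that $\spt(V)$ is covered by at
most $e^{\ell_j}-1$ balls of radius $r_j$. Put $\lam_j:=\ell_j/r_j$.

Choose a cutting at scale $r_0$ for $V$ and $T$. Inductively, choose a
cutting at scale $r_{j+1}$ for $T$ and for the family of pieces $T^j_\si$
of the $j$th cutting, the latter with weights $\lam_j^{-\dim\si}$. Then
\begin{equation}\label{eq:pieces}
\begin{gathered}
\sum_{\dim\si=k}\M(V^0_\si)\le C\lam_0^k\,\M(V),\qquad
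\sum_{\dim\si=k}\M(T^j_\si)\le C\lam_j^k\,\M(T),\\
\sum_{\dim\si+\dim\tau=k}\M\bigl((T^j_\si)^{j+1}_\tau\bigr)
\le C\lam_{j+1}^k\,\M(T).
\end{gathered}
\end{equation}
Let $\Pi_j$ be the chain map of the $j$th cutting, and define
\[
b_j:=\sum_\si(-1)^{\dim\si}\,x^j_\si\wedge\Pi_{j+1}T^j_\si.
\]
We claim that
\begin{equation}\label{eq:prism}
\d\Pi_0V=\Pi_0T,\qquad \d b_j=\Pi_{j+1}T-\Pi_jT.
\end{equation}
Only the second identity needs proof. Apply the Leibniz rule for the
augmented boundary, which sends vertices to $1$, and use
$\sum_iT^j_{i\tau}=(-1)^{\dim\tau+1}\d T^j_\tau$. The boundaries of the
first factors contribute
\[
\Pi_{j+1}T+\sum_\tau x^j_\tau\wedge\Pi_{j+1}\d T^j_\tau,
\]
and those of the second factors contribute
\[
-\sum_\si x^j_\si\wedge\Pi_{j+1}\d T^j_\si-\Pi_jT.
\]
This proves the claim.

Every simplex occurring in $b_j$ has diameter at most $4r_j$. For $d=2$,
the simplex and its coefficient lie in a ball of radius $4r_j$. The same
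holds for $\Pi_0V$ with $r_0$. By \eqref{eq:bdry} and \eqref{eq:pieces},
\begin{align}
|b_j|&\le C\lam_{j+1}^n\M(T),&
|\Pi_0V|&\le C\lam_0^{n+1}\M(V)&&(d=0),\label{eq:n0}\\
|b_j|&\le C\lam_{j+1}^{n-1}\M(T),&
|\Pi_0V|&\le C\lam_0^{n}\M(V)+C\lam_0^{n-1}\M(T)&&(d=2).\label{eq:n2}
\end{align}

\begin{proposition}[deformation]\label{prop:def}
If $\ell_j=O(j)$ as $j\to\infty$, then
\[
\Fill(T)\le C\,\M(T)\sum_{j\ge0}\epsilon(r_j)\,r_j\,\ell_{j+1}^{\,n}
+C\,\epsilon(s)\,\ell_0^{\,n+1}\,\M(V).
\]
\end{proposition}

\begin{proof}
Take $d=0$. By \eqref{eq:n0}, the series
\[
W:=\iota\Pi_0V+\sum_{j\ge0}\iota b_j
\]
converges in mass to a compactly supported integer rectifiable current
whose mass obeys the asserted bound. By \eqref{eq:prism}, $\d W$ is the
weak limit of $\iota\Pi_jT$. It remains to show that this limit is $T$;
then $W$ is an integral filling.

Fix a Lipschitz map $\pi=(\pi_0,\dots,\pi_n)\colon X\to\R^{n+1}$ and an
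index $j$. Put
\[
U_\si:=\pi_\#(T^j_\si-\iota\Pi_{j+1}T^j_\si).
\]
Then $\d U_\si=\sum_iU_{\si i}$ for $\dim\si<n$, and $U_\si$ has total
multiplicity zero for $\dim\si=n$. By \eqref{eq:pieces},
\[
\sum_{\dim\si=k}\M(U_\si)\le C_\pi\,r_j^{-k}\ell_{j+1}^{\,n}\M(T).
\]
Put $G_\si:=0$ for $\dim\si>n$. By downward induction, for increasing
$\si$ let $G_\si$ be the Euclidean cone from $\pi(x^j_{i_0})$ over
$U_\si-\sum_iG_{\si i}$, and extend by alternation. The base of this cone
is a cycle, because $\sum_{i,l}G_{\si il}=0$. It lies within distance
$C_\pi r_j$ of the apex. Inductively,
\[
\sum_{\dim\si=k}\M(G_\si)\le C_\pi\,r_j^{1-k}\ell_{j+1}^{\,n}\M(T).
\]
Thus $G:=\sum_iG_i$ fills $\pi_\#(T-\iota\Pi_{j+1}T)$, and
\[
|(T-\iota\Pi_{j+1}T)(\pi_0,\dots,\pi_n)|\le\M(G)
\le C_\pi\,r_j\ell_{j+1}^{\,n}\M(T).
\]
The right side tends to zero as $j\to\infty$.
\end{proof}

\section{Almost linear fillings}

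We first turn the qualitative statement (F2) into a rate.

\begin{proposition}[power bound]\label{prop:power}
For every $\theta>0$ we have $H(m)\le C_\theta m^\theta$ for all $m\ge1$.
\end{proposition}

\begin{proof}
Fix $q>n+1$. Let $Z$, $K$ and $V$ be as in Lemma~\ref{lem:ext}, with
$\M(Z)\le m$. We show that
\[
\kappa:=\inf\{\mu_y(t)/t^q:y\in\spt(V),\ 0<t\le K\}
\]
is at least some $c_q>0$. Then $c_qK^q\le\M(V)\le Cm^{(n+1)/n}$, which
proves the proposition because $q$ is arbitrary.

By Lemma~\ref{lem:ext}(3), $\kappa>0$. Choose $x\in\spt(V)$ and $t\le K$
with $\mu_x(t)\le2\kappa t^q$. Then $2\kappa\ge\delta t^{n+1-q}$, so it
suffices to bound $t$ from above in terms of $X,n,q$.

Pick $u\in(t/4,t/2)$ such that $\mu_x'(u)\le4\mu_x(t)/t$, the current
$V':=V\on B_x(u)$ is integral, and Lemma~\ref{lem:ext}(2) holds at $u$.
Since $\M(V')\ge\kappa(t/4)^q$,
\[
\M(\d V')\le9\mu_x(t)/t\le C_q\M(V')/t.
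\]
For $r\le t$, the balls of radius $r/2$ about the points of an
$r$-separated subset of $\spt(V')$ are disjoint and lie in $B_x(t)$. Each
has $\|V\|$-measure at least $\kappa(r/2)^q$. Hence $\spt(V')$ is covered
by $2(2t/r)^q$ balls of radius $r$.

Let $D\ge2$. Apply Proposition~\ref{prop:def} (deformation) to $V'$ with
$s:=t/D$ and $\ell_j:=C_q(j+\log D)$. As $V'$ is minimizing and non-zero,
we may divide by $\M(V')$, and we get
\[
1\le C_q\frac{(\log D)^n}D+C_q\,\epsilon(t/D)(\log D)^{n+1}.
\]
Fix $D$ so large that the first term is at most $1/2$. By \eqref{eq:eps},
$t$ is then bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fill}, parts (1) and (2)]
Put $\nu:=n$ in case~(1) and $\nu:=n-1$ in case~(2), and write
$L:=\log m$. We show that for large $m$,
\begin{equation}\label{eq:rec}
H(m)\le CL^\nu(\log L)\,H(CL^{n(n+2)}).
\end{equation}
Proposition~\ref{prop:power} then gives $H(m)\le CL^{\nu+1}$. Inserting
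this into \eqref{eq:rec} gives $H(m)\le CL^\nu(\log L)^{\nu+2}$, as
required.

Let $Z$, $K$ and $V$ be as in Lemma~\ref{lem:ext}, with $\M(Z)\le m$, and
put $T:=\d V$. We have to bound the ratio $\M(V)/\M(T)>K$. Let $s=2^J$ lie
in $[L^{n+2},2L^{n+2}]$, and put $h:=H(Cs^n)$ for a sufficiently large
$C$. By Proposition~\ref{prop:power}, $hL^{n+1}/s\to0$ as $m\to\infty$.
Since $\M(V)\le Cm^{(n+1)/n}$, we may take
\[
\ell_j:=C(L+\max\{0,j-J\})
\]
in Section~\ref{ss:approx}.

In case~(1), Proposition~\ref{prop:def} and \eqref{eq:eps} yield
\[
\M(V)=\Fill(T)\le C(J+1)hL^n\,\M(T)+C\frac{hL^{n+1}}s\,\M(V).
\]
For large $m$ the last term can be absorbed, and \eqref{eq:rec} follows.

In case~(2) we take $d=2$. Let $C_xS$ be the geodesic cone from $x$ over
$S$ given by the bicombing~\cite[Section~2.7]{KL}. It is additive in $S$,
and $\d C_xS=S-C_x\d S$ if $\dim S\ge1$. If $x$ and $\spt(S)$ lie in an
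$r$-ball, then so does $C_xS$, and its mass is at most $Cr\,\M(S)$. Fix a
total order on $X$. For $x_0<\dots<x_k$ put
\[
(x_0\wedge\dots\wedge x_k)*S:=C_{x_0}\cdots C_{x_k}S,\qquad 1*S:=S,
\]
and extend linearly. With the augmented boundary, for a $k$-chain $c$ and
$\dim S\ge1$,
\[
\d(c*S)=(\d c)*S+(-1)^{k+1}c*\d S.
\]
We realize chains with coefficients in $\Zc1(X)$ as currents by
$\jmath(\Delta\otimes\gamma):=\Delta*\gamma$.

Suppose that an $(n-1)$-simplex $\Delta$ and a $1$-cycle $\gamma$ lie in a
ball of radius $4r$, where $r\le s$. Split $\gamma$ into loops $\gamma_i$
as in Section~\ref{ss:loops}. Each $(\d\Delta)*\gamma_i$ is an $n$-cycle
of mass at most $Cr^{n-1}\M(\gamma_i)\le Cr^n$. Therefore
\[
\Fill((\d\Delta)*\gamma)\le Chr^{n-1}\M(\gamma).
\]
Apply this to each term of $\Pi_0V$ and of $b_0,\dots,b_{J-1}$. By
\eqref{eq:prism} and \eqref{eq:n2},
\[
\Fill(\jmath\Pi_JT)\le C(J+1)hL^{n-1}\M(T)+C\frac{hL^n}s\,\M(V).
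\]

It remains to compare $T$ with $\jmath\Pi_JT$. We use the $J$th cutting,
for which $r_J=1$. Put $R_{-1}:=T$ and
$R_k:=\sum_{\dim\si=k}x_\si*\d T_\si$, so that $R_{n-2}=\jmath\Pi_JT$.
For $0\le k\le n-2$, Lemma~\ref{lem:cut}(2) gives
\[
\d\sum_{\dim\si=k}x_\si*T_\si=(-1)^k(R_{k-1}-R_k).
\]
By \eqref{eq:pieces}, the chain on the left has mass at most
$CL^k\M(T)$. Hence $\Fill(T-\jmath\Pi_JT)\le CL^{n-2}\M(T)$. Adding the
two estimates and absorbing the term with $\M(V)$ proves \eqref{eq:rec}.
\end{proof}

\section{The optimal bound in rank two}

In this section $X$ is $\CAT(0)$ and $n=2$. For a base point $p$, let
$\Sigma(t)$ be the sphere of radius $t$ about $p$, and let $P_t$ be the
radial projection onto $B_p(t)$. The maps $P_t$ are $1$-Lipschitz, and
$P_{t'}P_t=P_{t'}$ for $t'\le t$. We identify closed Lipschitz curves with
their currents.

\begin{lemma}[loops in spheres]\label{lem:loop}
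There is a constant $D=D(X)\ge1$ with the following property. Let $\gamma$
be a closed curve of length $l$ in $\Sigma(t)$, and let
$0<t'\le t-4Dl-1$. Then $P_{t'\#}\gamma$ has a filling $W$ in $\Sigma(t')$
with $\M(W)\le5D^2l$. The support of $W$ lies within distance $2l$ of one
point of $P_{t'}\circ\gamma$, and it is covered by at most $2l+1$ balls of
radius $D$.
\end{lemma}

\begin{proof}
Fix a point $x_0$ of $\gamma$, and let $u$ be the distance function to the
segment $[p,x_0]$. It is convex, and $u\circ P_\rho\le u$ for all $\rho$.
If $y\in\Sigma(\rho)$ with $\rho\le t$, then
\begin{equation}\label{eq:ray}
d(y,P_\rho x_0)\le2u(y).
\end{equation}

Let $c$ be any closed curve of length at least $1$ in $\Sigma(\rho)$,
where $2D<\rho\le t$. Put $U:=\max_cu$ and $P:=P_{\rho-D}$. We claim that
if $D$ is large, then one of the following holds:
\begin{enumerate}
\item[(a)] $u\le U-1$ on $P\circ c$;
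\item[(b)] $c$ has a subarc of length $l'\le D$ whose endpoints $y,y'$
satisfy $d(Py,Py')\le l'-1$.
\end{enumerate}

Suppose that both fail. Then $c$ is longer than $D$, since otherwise (b)
holds for the whole curve. Parametrize $c$ by arc length so that
$u(Pc(0))>U-1$, and put
\[
q(v,w):=P_{\rho-w}c(v)\qquad(|v|\le D/2,\ 0\le w\le D).
\]
Then $u\circ q\le U$, $u(q(0,w))>U-1$, and
\[
|v-v'|-1<d(q(v,w),q(v',w))\le|v-v'|.
\]
In particular $4U\ge D-1$ by \eqref{eq:ray}. By the $\CAT(0)$ inequality,
the midpoint of $q(v,w)$ and $q(-v,w)$ is within distance $\sqrt D$ of
$q(0,w)$. The convexity of $u$ therefore gives
\[
u\circ q\ge U-2-2\sqrt D.
\]

For $0\le z\le D/10$, let $f(v,w,z)$ be the point at the fraction $z/U$ of
the way from $q(v,w)$ to its nearest point on $[p,x_0]$. The map $f$ is
$1$-Lipschitz in each variable, and
\[
d(f(v,w,z),q(v,w))\le z,\qquad u(f(v,w,z))\le U-z.
\]
We estimate the distances between the images of opposite faces of the
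parameter box.
\begin{itemize}
\item For the $w$-faces, $d(p,\cdot)$ gives the lower bound $D-D/5$.
\item For the $v$-faces, the distance from $q(D/2,w)$ to $q(-D/2,w')$ is
at least $\max\{|w-w'|,\,D-1-|w-w'|\}$. This gives $(D-1)/2-D/5$.
\item For the $z$-faces, $u$ gives $D/10-2-2\sqrt D$.
\end{itemize}
For large $D$, all three bounds exceed $D/20$.

We now use Besicovitch's argument. For each pair of faces, let $\psi_i$ be
the distance to the image of one of them, truncated at $D/20$. Then
$(\psi_1,\psi_2,\psi_3)\circ f$ sends the faces of the box into the
corresponding faces of $[0,D/20]^3$, so it has degree $\pm1$ on the
boundary. Every filling $V$ of the $f$-image of the boundary of the box
thus satisfies
\[
\M(V)\ge|V(1,\psi_1,\psi_2,\psi_3)|=(D/20)^3.
\]
But this cycle has mass at most $CD^2$ and lies in a ball of radius $3D$.
For large $D$ this contradicts (F2), and the claim follows.

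In case~(a), replace $c$ by $c':=P_{\rho-2D}\circ c$. In case~(b), replace
the arc of $P\circ c$ between $Py$ and $Py'$ by the geodesic, and let $c'$
be the projection of the new curve to $\Sigma(\rho-2D)$. The arc and the
geodesic bound a cone from $Py$ of mass at most $2D^2$, contained in
$B_{Py}(D)$. Hence, in both cases, $P_{\rho-2D\#}c-c'$ bounds a chain in
$\Sigma(\rho-2D)$ of mass at most $2D^2$, supported in a ball of radius
$D$. Neither the length nor the maximum of $u$ increases from $c$ to $c'$,
and their sum drops by at least $1$.

For $\gamma$ this sum is at most $2l$. So after at most $2l$ steps we
reach a curve of length less than $1$, which we fill by a cone from one of
its points. Project all the chains obtained to $\Sigma(t')$, and let $W$
be their sum. The mass and covering bounds follow. Since $u\le l$ on
$\spt(W)$, so does the distance bound, by \eqref{eq:ray}.
\end{proof}

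\begin{proof}[Proof of Theorem~\ref{thm:fill}, part (3)]
Let $m$ be large, and let $Z$, $K$ and $V$ be as in Lemma~\ref{lem:ext},
with $\M(Z)\le m$. The support of $V$ is covered by $N\le Cm^{3/2}$ unit
balls. Restricting $V$ to a suitable connected component of their union,
we keep the inequality $\M(V)>K\,\M(\d V)$ and achieve
$\spt(V)\subset B_p(2N)$ for some $p$. Put $T:=\d V$, so that
$\M(T)\le Cm^{3/2}$. It suffices to prove that
$\Fill(T)\le C(\log m)\M(T)$.

Put
\[
A:=15D^2,\qquad s:=192A\log m,\qquad \tau:=35Ds,\qquad J:=N+1.
\]
By the coarea inequality there are radii $t_k\in(2k\tau,(2k+1)\tau)$,
$k=1,\dots,J$, such that the currents $T_k:=T\on B_p(t_k)$ are integral
and $\sum_k\M(\d T_k)\le\M(T)$. Note that $T_J=T$. Write
$R_k:=T_k-T_{k-1}$ for $k\ge2$.

Starting with $Y_J:=0$, we construct chains $Y_k$ in $\Sigma(t_k)$ with
$\d Y_k=\d T_k$ such that
\begin{equation}\label{eq:half}
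\M(Y_{k-1})\le\tfrac12\M(Y_k)+A\,\M(\d T_k)+\M(R_k).
\end{equation}
Summation shows that the masses of the $Y_k$ constructed up to any stage
add up to at most $C\,\M(T)$. We also maintain that $\spt(Y_k)$ is covered
by $(J-k)N'$ balls of radius $D+(J-k)/J$, where $N':=N+CJ\,\M(T)$. For
large $m$, this number is at most $m^5$.

Suppose that $Y_k$ is given, with $k\ge2$, and put $P:=P_{t_{k-1}}$. Apply
Lemma~\ref{lem:cut} (cutting) to $Y_k$, with $r=s$, with
$\lam=6(\log m)/s$, and with centers in $\spt(Y_k)$. This writes $Y_k$ as a
sum of pieces $Y^i$, each in a ball of radius $2s$ centered on
$\Sigma(t_k)$, with
\[
\sum_i\M(\d Y^i)\le\M(\d T_k)+16\lam\,\M(Y_k)
=\M(\d T_k)+\frac{\M(Y_k)}{2A}.
\]
Split each $\d Y^i$ into loops of length at most $8s$ as in
Section~\ref{ss:loops}. Project them to $\Sigma(t_k-2s)$ and apply
Lemma~\ref{lem:loop} with $t'=t_{k-1}$. This is possible because
$t_k-t_{k-1}>\tau$. Summing over the loops, we obtain a filling $W^i$ of
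$P_\#\d Y^i$ in $\Sigma(t_{k-1})$ with $\M(W^i)\le A\,\M(\d Y^i)$. The
cycle $P_\#Y^i-W^i$ lies in a ball of radius $C\tau$. Define
\[
Y_{k-1}:=\sum_iW^i-P_\#R_k.
\]
Then $\d Y_{k-1}=\d T_{k-1}$, and \eqref{eq:half} holds.

We check the covering property. Loops shorter than $1/(2J)$ lie in
$\spt(Y_k)$, so their fillings lie within distance $1/J$ of
$P(\spt(Y_k))$. These are covered by the old balls, projected and enlarged
by $1/J$. A loop of length $l\ge1/(2J)$ needs at most $2l+1\le(2J+2)l$ new
balls of radius $D$, and the total length of all loops is at most
$C\,\M(T)$. Finally, $P(\spt(T))$ needs $N$ balls. This completes the
construction.

Consider the cycles $Z_k:=T_k-Y_k$. The geodesic homotopy from the
identity to $P$ is stationary on $B_p(t_{k-1})$ and moves points of
$B_p(t_k)$ by at most $3\tau$. Hence
\[
\Fill(Z_k-P_\#Z_k)\le C\tau\,(\M(R_k)+\M(Y_k)).
\]
Moreover $Z_{k-1}-P_\#Z_k=\sum_i(P_\#Y^i-W^i)$. Coning off each summand,
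we get
\[
\Fill(Z_{k-1}-P_\#Z_k)\le C\tau\,(\M(Y_k)+\M(\d T_k)).
\]
The cycle $Z_1$ lies in $B_p(3\tau)$, so $\Fill(Z_1)\le C\tau\,\M(T)$.
Since $Z_J=T$, the sum of these estimates is
$\Fill(T)\le C\tau\,\M(T)\le C(\log m)\,\M(T)$.
\end{proof}

\section{Morse Lemmas}

We return to the general setting. By Theorem~\ref{thm:fill}, for each
$\alpha<\alpha_X$ there is a $\beta$ with $\alpha(\beta+1)<1$ such that
every $Z\in\Zc n(X)$ satisfies
\[
\Fill(Z)\le\Phi(\M(Z)),\qquad \Phi(y):=C_\beta\,y\,(\log(e+y))^\beta.
\]
We combine this with repeated slicing, following the scheme
of~\cite[Proposition~4.5]{KL}, but with steps much shorter than the
radius.

\begin{lemma}[halving the radius]\label{lem:halve}
Let $\alpha,\beta,\Phi$ be as above, let $Q\ge1$, and let $R$ be
sufficiently large in terms of these data. Suppose that $f\ge0$ is
non-decreasing on $[R/2,R]$, that $g\ge0$ is a number, that
$f(R),g\le\exp(R^\alpha)$, and that
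\[
f(r)\le\Phi\Bigl(g+\frac{Qf(r')}{r'-r}\Bigr)\qquad(R/2\le r<r'\le R).
\]
Then $f(R/2)\le1+Rg$.
\end{lemma}

\begin{proof}
Choose $\theta$ with $\alpha\beta<\theta<1-\alpha$, and put $h:=R^\theta$.
For large $R$ and $R/2+h\le r\le R$,
\[
f(r-h)\le C_\beta R^{\alpha\beta}\bigl(g+Qf(r)/h\bigr)\le Rg/2+f(r)/e.
\]
Apply this $\lceil R^\alpha\rceil$ times, starting at $r=R$. This is
possible since $\lceil R^\alpha\rceil h\le R/2$ for large $R$.
\end{proof}

Both applications of the lemma rest on the following observation. Let
$Z\in\Zl$, put $f(r):=\Fill_{x,r}(Z)$, and let $r<r'$. Let $V$ be a
competitor for $f(r')$. For a set of $t\in(r,r')$ of positive measure, the
slice $T_t$ of $V$ satisfies $\M(T_t)\le\M(V)/(r'-r)$. The current
$Z\on B_x(t)+T_t=\d(V\on B_x(t))$ is a cycle, and each of its fillings is
a competitor for $f(r)$. Thus
\begin{equation}\label{eq:step}
f(r)\le\Phi\bigl(\|Z\|(B_x(t))+\M(T_t)\bigr).
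\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
Let $2a<R<d(x,Y)$, and suppose that $f(R)<\exp(R^\alpha)$. For almost
every $t\in(R/2,R)$, quasi-minimality gives
$\|Z\|(B_x(t))\le Q\,\M(T_t)$ in \eqref{eq:step}. Hence
Lemma~\ref{lem:halve} applies, with $g=0$ and with $Q+1$ in place of $Q$.
For large $R$ it yields $f(R/2)\le1$, which contradicts (F4).
\end{proof}

\begin{proposition}[partial filling]\label{prop:part}
Let $0<\alpha<\alpha_X$. Suppose that $S\in\Il$ has $(E,\alpha)$-growth at
$x$ and is weakly asymptotic to an area-minimizing $S'\in\Il$, possibly
zero. Then for all $r\ge C_\alpha(\log E)^{1/\alpha}$,
\begin{align*}
\Fill_{x,r}(S-S')&\le1+8r\,\|S\|(B_x(4r)),\\
\|S'\|(B_x(r))&\le\|S\|(B_x(2r))+\Fill_{x,2r}(S-S')/r.
\end{align*}
\end{proposition}

\begin{proof}
Put $Z:=S-S'$ and $g(R):=2\|S\|(B_x(R))$. In the observation above, the
minimality of $S'$ gives
\[
\|S'\|(B_x(t))\le\|S\|(B_x(t))+\M(T_t).
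\]
This proves the second inequality. With \eqref{eq:step}, it also shows
that $f(r)\le\Phi(g(R)+2f(r')/(r'-r))$ for $r<r'\le R$.

Fix $\alpha'\in(\alpha,\alpha_X)$, and put
$R_1:=C_\alpha(\log E)^{1/\alpha}$. If $C_\alpha$ is large, then for all
$R\ge R_1$, Lemma~\ref{lem:halve} is available for the exponent $\alpha'$,
and
\[
1+Rg(R)\le1+2R\exp(2R^\alpha)\le\exp((R/2)^{\alpha'}).
\]
By hypothesis there is an $\alpha''\in[\alpha',\alpha_X)$ such that
$f(R)\le\exp(R^{\alpha''})$ for all large $R$. Starting from such an $R$,
apply the lemma once with $\alpha''$ and then repeatedly with $\alpha'$.
This gives
\[
f(R'/2)\le1+R'g(R')\quad\text{for all }R'=2^{-k}R\ge R_1.
\]
For $r\ge R_1$ we can arrange that $R'=2r$, and the first inequality
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:morse}]
We prove a slightly more general statement. Let $S$ and $S'$ be as in
Proposition~\ref{prop:part}, and suppose that $Z=S-S'$ is
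$(Q,a)$-quasi-minimizing mod $Y$ and that $x\in\spt(Z)$. We claim that
$d(x,Y)\le r:=b(\log E)^{1/\alpha}$. The theorem is the case $S'=0$.

Fix $\alpha'\in(\alpha,\alpha_X)$. If $r<d(x,Y)$ and $b$ is large, then
Theorem~\ref{thm:div} (divergence) and Proposition~\ref{prop:part} give
\[
\exp(r^{\alpha'})\le\Fill_{x,r}(Z)\le1+8r\exp(5r^\alpha).
\]
As $r\ge b$, this is impossible for large $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amorse}]
Fix $p$, and choose $r_i\to\infty$ such that $S_i:=S\on B_p(r_i)$ is
integral. Let $\tilde S_i$ be a minimizing filling of $\d S_i$. The cycle
$S_i-\tilde S_i$ has compact support, so Proposition~\ref{prop:part}
applies at $p$. It bounds the masses of the $\tilde S_i$ on every ball,
uniformly in $i$. By (F3), a subsequence converges in the local flat
topology to a minimizing $\tilde S$ with $\d\tilde S=\d S$, and
\[
\Fill_{p,r}(S-\tilde S)\le\limsup_i\Fill_{p,r}(S_i-\tilde S_i)
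\le1+8r\,\|S\|(B_p(4r))
\]
for all large $r$. Thus $S$ and $\tilde S$ are weakly asymptotic.

For any such $\tilde S$, the cycle $S-\tilde S$ is
$(Q,a)$-quasi-minimizing both mod $\spt(\tilde S)$ and mod $\spt(S)$. The
statement established in the preceding proof gives the two required
distance bounds.
\end{proof}

If $\|S\|(B_p(r))=O(r^n)$, then Proposition~\ref{prop:part} shows that
$F_\infty(S-\tilde S)<\infty$. By~\cite[Proposition~4.5]{KL}, this implies
that $F_\infty(S-\tilde S)=0$ and that the asymptotic density of
$\tilde S$ is at most that of $S$. In this case weak asymptoticity to a
minimizer therefore agrees with the notion used in~\cite{KL}.

\begin{proof}[Proof of Corollary~\ref{cor:vis}]
By Lemma~7.2 and Theorem~7.3 in~\cite{KL}, there is a cycle $S_0$,
supported in the union of the rays from $p$ to the limit set of $S$, such
that $F_\infty(S-S_0)=0$ and $\|S_0\|(B_p(r))\le C_0r^n$ for all $r$. The
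cycle $Z:=S-S_0$ is $(Q,a)$-quasi-minimizing mod $\spt(S_0)$, and
\[
\|Z\|(B_x(r))\le2C_0(d(p,x)+r+a)^n.
\]
Hence $Z$ has $(E,\alpha)$-growth at $x$, with $E$ a constant multiple of
$(e+d(p,x))^n$. If $x\notin\spt(S_0)$, then $x\in\spt(Z)$, and
Theorem~\ref{thm:morse} (Morse Lemma) gives the result.
\end{proof}

\end{document}
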